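\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{defin}{Definition}
\newtheorem{corol}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{exa}{Example}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\tP}{\tilde{P}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\het}{\theta}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Quasi-ballistic transport]
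{On quasi-ballistic transport for the wind-tree billiard with
irrational angles}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the displacement of a billiard ball in the plane with a
$\Z^2$-periodic family of parallelogram obstacles whose angles are
irrational multiples of $\pi$. The ball has no drift. Nevertheless,
for every irrational angle, and for all sizes and orientations of the
obstacle outside a null and meagre set, the moment of any order $q>0$
of the displacement at time $t$ is $t^{q-o(1)}$. This determines the
transport exponents for a family of irrational polygonal Lorentz gases,
including tables with finite horizon. The proof constructs almost
invariant functions from conformal maps of the unfolded table. They
correlate with the velocity because Hecke $L$-functions of $\QQ(i)$
do not vanish at $1$.
\end{abstract}

\maketitle

\tableofcontents

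\section*{Introduction}

P.~and T.~Ehrenfest \cite{Eh} proposed the wind-tree model as a
mechanical model of diffusion: a point particle travels in the plane
and bounces off polygonal obstacles. Its periodic version goes back to
Hardy and Weber \cite{HW}. Conze and Gutkin \cite{CG} placed it in the
framework of periodic polygonal surfaces. There the billiard is a skew
product over the billiard on a compact quotient, and the cocycle is the
displacement of the ball. They proved that a $\Z$-periodic billiard with
an ergodic quotient is conservative. For $\Z^2$-periodic obstacles with
generic angles they obtained a dichotomy: either the billiard is
recurrent, or the displacement grows at least diffusively along a
sequence of times. The growth of the displacement is also the quantity
measured in the physics literature. It is the subject of this work.

When the angles are rational multiples of $\pi$, the problem can be
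renormalized by the Teichm\"uller flow, and much is known. For
rectangles aligned with the lattice and almost every direction, the
billiard is recurrent \cite{AH}, it is not ergodic \cite{FU}, and its
orbits have diffusion rate $2/3$ \cite{DHL,CE}. See \cite{Ba} for time
averages and \cite{CHLP} for exceptional directions. Delecroix and Zorich
\cite{DZ} found obstacles with arbitrarily small diffusion rates, and
asked which shapes give rates close to $1$.

When an angle is irrational, the unfolded table has infinite genus even
after division by the lattice, and this theory does not apply. The
billiard in a topologically generic compact polygon is ergodic
\cite{KMS}. Ergodicity of all irrational triangles was proved recently in
\cite{OA}, using the harmonic analysis of Forni and Moll \cite{FM}. These
results give no lower bounds on ergodic integrals, and what is believed
about transport comes from simulations. Sanders and Larralde \cite{SL}
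observed normal diffusion in typical irrational channels with finite
horizon, but superdiffusion whenever the scatterers have parallel sides.
Jepps and Rondoni \cite{JR} reported exponents near $1.85$ for the mean
square displacement in irrational channels with parallel walls. To our
knowledge, the exponent of the mean square displacement has not been
determined for any irrational periodic polygonal billiard.

\medskip

Our results concern the table obtained from the classical wind-tree model
by replacing the rectangle with a parallelogram of angle $\ga$, where
$\ga/\pi$ is irrational. Let $\vp_t$ be the displacement at time $t$, and
let $\mu$ be the normalized Liouville measure on the compact quotient.
There is no drift: $\vp_t/t\to0$ almost everywhere. See
Proposition~\ref{drift_prop}. Now fix any irrational angle and any ratio
of the sides. We prove that for all but countably many orientations of the
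obstacle, and then for all but countably many sizes,
$$
\int|\vp_t|^q\,d\mu=t^{\,q-o(1)}\qquad\text{for every }q>0.
$$
See Theorem~\ref{main_thm}. No Diophantine condition is imposed on $\ga$,
the obstacles need not be small, and the estimate holds along all
times $t\to\infty$.

Thus the mean square displacement is $o(t^2)$, yet it eventually exceeds
$t^{2-\ve}$ for every $\ve>0$. This proves, for these tables, that parallel
sides cause superdiffusion, and the exponent is the largest possible.
The velocity autocorrelation does not decay like any power of $t$. See
Corollary~\ref{tail_cor}. The effect does not come from free flights, since
it also occurs with finite horizon. See Example~\ref{horizon_exa}. It is
compatible with recurrence: rolling the table into a cylinder gives a
conservative $\Z$-periodic billiard with the same exponents. See
Corollary~\ref{cylinder_cor}.

Our lower bound is a statement about moments. It shows that orbits with
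$|\vp_t|\ge t^{1-\ve}$ have probability at least $t^{-\ve}$. We do not prove
that almost every orbit has diffusion rate $1$ in the pointwise sense of
\cite{DHL,DZ}, and we do not decide whether the billiard in the plane is
recurrent.

\medskip

The method is complex analytic. The unfolded table, divided by the
central symmetry of the obstacle, is conformally a plane. Let $Z$ be the
flat coordinate, and consider functions holomorphic in $Z+z\bar Z$, where
$|z|<1$. If $z$ is close to $-e^{2i\het}$, such functions are almost
constant in the direction $\het$. Producing invariant objects from boundary
values in this disc is an idea of Forni \cite{Fo97,Fo02}. We allow our
functions a singularity $r^{-\la}$ at a vertex of the obstacle, $r$ being
the distance to it. The possible exponents $\la$ accumulate at $0$ because
$\ga/\pi$ is irrational.

In finite genus, the corresponding holomorphic forms make up the
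subbundles of Yu and Zuo \cite{YZ}. Eskin, Kontsevich, M\"oller and Zorich
\cite{EKMZ} used them to show that the top Lyapunov exponents of
hyperelliptic strata tend to $1$ with the genus. We have no Lyapunov
exponents at our disposal. Instead, we define the functions by an integral
of Faber type \cite{Po} and estimate them by Koebe's theorem.

It remains to see that these functions correlate with the velocity. The
correlation is a Taylor coefficient at $z=0$, and it depends analytically
on the table. We expand it for small obstacles. One term of the expansion
is a value at $1$ of a Hecke $L$-function, and so it is not zero.

\medskip

The paper is arranged as follows. Section~\ref{setting} defines the tables,
uniformizes their unfolding, and lists the facts from function theory that
we use. Section~\ref{growth} contains the main theorem and its
applications. Its proof rests on the two remaining sections. In
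section~\ref{criterion} we construct the almost invariant functions and
obtain a criterion for fast transport. In section~\ref{nonvanishing} we
verify the criterion.

\section{The setting and preliminaries}    \label{setting}

Throughout, $0<\ga<\pi$ and $b_0,b_1>0$ are fixed, and $\ga/\pi$ is
irrational. We denote by $C$ positive constants whose value may change from
line to line.

\subsection{The Lorentz gas with parallelogram obstacles}  \label{gas_sub}
\hfill \break We identify the plane with $\C$ and denote the coordinate by
$\xi$. The obstacle is
$$
O=\{s_0b_0+s_1b_1e^{i\ga}:\ |s_0|,|s_1|\le 1/2\}.
$$
It is convenient to fix the obstacle and vary the square lattice. For
$\ell=|\ell|e^{i\rho}\ne0$ set $\Lambda=\ell\,\Z[i]$. We say that $\ell$ is
{\em admissible} if the translates $O+\om$, $\om\in\Lambda$, are pairwise
disjoint, i.e., if $2O\cap\Lambda=\{0\}$. The admissible parameters form a
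connected open set, which meets each ray $\arg\ell=\rho$ in a half-line. Set
$$
\tP=\C\setminus\bigcup_{\om\in\Lambda}\operatorname{interior}(O+\om),
\qquad P=\tP/\Lambda.
$$
Division by $\ell$ turns $\tP$ into the $\Z^2$-periodic table with obstacle
$O/\ell$. Thus $\rho$ determines the orientation of the obstacle and
$1/|\ell|$ its size.

Let $T^t$ be the billiard flow on $P$, let $\mu$ be the normalized Liouville
measure, and let $v\in\C$ be the velocity. The null set of orbits that hit a
vertex is discarded. We call $v_h=\re(e^{-i\rho}v)$ the {\em horizontal
velocity}. The {\em displacement} and the {\em horizontal displacement} are
$$
\vp_t=\int_0^tv\circ T^s\,ds,\qquad x_t=\int_0^tv_h\circ T^s\,ds.
$$
Note that $|x_t|\le|\vp_t|\le t$.

\subsection{The unfolding and its uniformization}   \label{unfold_sub}
\hfill \break For $n\in\Z$ define the linear isometry $g_n$ by
$$
g_n(\xi)=e^{in\ga}\xi\quad(n\text{ even}),\qquad
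g_n(\xi)=e^{i(n+1)\ga}\bar\xi\quad(n\text{ odd}).
$$
Let $P^n$ be a copy of $P$ with the four vertices removed. We glue $P^n$ to
$P^{n+1}$ along the two sides parallel to $e^{i\ga}$ if $n$ is even, and
along the two other sides if $n$ is odd. The maps $g_n$ and $g_{n+1}$ agree
on the direction of these sides. Hence the local coordinates
$Z=g_n(\xi)+\text{const}$ make the result a connected translation surface
$S$. We denote its area element by $dA$.

The surface $S$ has two commuting symmetries. The shift $\si:P^n\to P^{n+2}$
multiplies $dZ$ by $e^{2i\ga}$. The involution $\iota$, given in each copy by
$\xi\mapsto-\xi$, multiplies $dZ$ by $-1$. Let $\M$ be the quotient of
$S\times\R/2\pi\Z$ by $(p,\het)\mapsto(\si p,\het+2\ga)$. The flow that moves
$p$ in the direction $\het$ makes $\M$ a double cover of the billiard phase
space of $P$, the velocity on $P^n$ being $v=g_n^{-1}(e^{i\het})$. We work on
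$\M$ from now on, keeping the notation $T^t,\mu$, and we write $\|\cdot\|_q$
for the norm in $L^q(\M,\mu)$. The generator of $T^t$ is
$X=e^{i\het}\partial_Z+e^{-i\het}\partial_{\bar Z}$. Set $\rho_0=\rho$ and
$\rho_1=2\ga-\rho$. Then for $n=0,1$
\begin{equation}   \label{rho_eq}
v_h=\cos(\het-\rho_n)\ \text{ on }P^n,\qquad
g_n\Lambda=|\ell|e^{i\rho_n}\Z[i].
\end{equation}

Set $Q=S/\iota$. It is a Riemann surface, with local coordinate $Z^2$ at the
fixed points of $\iota$. We identify functions on $Q$ with $\iota$-invariant
functions on $S$.

At the vertex $(b_0-b_1e^{i\ga})/2$ the table has the angle
$$
\al=\pi+\ga.
$$
Choose $r_0>0$ so that the sector of radius $2r_0$ at this vertex is embedded
in $P$ and disjoint from its image under $\iota$. The sectors of radius $r_0$
in all the copies $P^n$ form an open set $N$, which embeds in $Q$. On $N$ let
$Z$ vanish at the vertex, and choose a branch $\zeta_0=\log Z$. It maps $N$
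onto the half-plane $\re\zeta<\log r_0$. The shift $\si$ turns $N$ through two
sectors and multiplies $Z$ by $e^{2i\ga}=e^{2i\al}$. Since $e^{4i\al}\neq1$, this
gives $\zeta_0\circ\si=\zeta_0+2i\al$. We define a $\si$-invariant function on
$Q$ by $r=|Z|$ on $N$, and $r=r_0$ off $N$.

We will also allow $\ell=\infty$. In that case $P$ is the exterior of the single
obstacle $O$, and we add to each $P^n/\iota$ its point at infinity, with local
coordinate $g_n(\xi)^{-2}$. When necessary, we write $Q_\ell$ for $Q$.

\begin{lem}   \label{plane_lem}
Let $\ell$ be admissible or infinite. There is a conformal isomorphism
$w:Q\to\C$ such that
$$
w\circ\si=w+2i\al,\qquad w=\zeta_0+O(|e^{\pi\zeta_0/\al}|)\ \text{ on }N.
$$
If $\ell$ is finite, then $|\nabla w|$ is integrable on $P^0\cup P^1$.
\begin{proof}
The quotient of the torus $\C/\Lambda$, or of the Riemann sphere, by
$\xi\mapsto-\xi$ is a sphere. Hence $P/\iota$ is a closed disc. Its boundary
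consists of two segments, and it has two vertices. The surface $Q/\si$ is the
double of this disc, punctured at the two vertices. The cone angles there are
finite, so $Q/\si$ is conformally $\C\setminus\{0\}$. Let $k$ be a coordinate on it
that tends to $0$ at the vertex of $N$. Since $Q$ is a connected infinite
cyclic cover of $Q/\si$, the function $w=(\al/\pi)\log k$ is an isomorphism
$Q\to\C$. Both $k$ and $e^{\pi\zeta_0/\al}$ are local coordinates at the puncture.
After adding a constant to $w$, we obtain the two formulas. The gradient of
$w$ is $O(1/d)$ at distance $d$ from a vertex, and it is bounded elsewhere on
$P^0\cup P^1$.
\end{proof}
\end{lem}

Lemma~\ref{plane_lem} is the reason for considering parallelograms. For general
obstacles the corresponding surface has infinite genus.

\subsection{Univalent and quasiconformal maps}   \label{qc_sub}
\hfill \break We will use three classical facts.

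\smallskip
\noindent(A) (Koebe, see \cite{Po}.) If $G$ is univalent in the disc of radius
$\de$ about $\zeta$ and omits the value $c$ there, then
$|G'(\zeta)|\le4|G(\zeta)-c|/\de$.

\smallskip
\noindent(B) (Ahlfors and Bers \cite{AB}.) If $\nu\in L^\infty(\C)$ and
$\|\nu\|_\infty<1$, there is a unique quasiconformal homeomorphism $f^\nu$ of
$\C$ with Beltrami coefficient $\nu$ that fixes $0$ and $1$. If $\nu$ depends
holomorphically on parameters, then so does $f^\nu(a)$ for each $a$, and it is
jointly continuous.

\smallskip
\noindent(C) (Quasisymmetry, see \cite[section 3.10]{AIM}.) If
$\|\nu\|_\infty\le1/4$, so that $f=f^\nu$ is $5/3$-quasiconformal, then
$$
\frac{|f(a)-f(b)|}{|f(a)-f(c)|}\le C\left(\frac{|a-b|}{|a-c|}\right)^{3/5}
\quad\text{whenever }0<|a-b|\le|a-c|,
$$
with an absolute constant $C$.

\section{Growth of the displacement}   \label{growth}

\subsection{Absence of drift}    \label{drift_sub}
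\hfill \break The next proposition is not needed for the lower bounds. It shows
that the motion is not ballistic. The method is that of \cite{OA}, which treats
triangles; inequality~\eqref{energy_eq} comes from there and from \cite{FM}. We
include a short version for our tables.

\begin{prop}   \label{drift_prop}
For every admissible $\ell$ we have $\vp_t/t\to0$ almost everywhere.
\begin{proof}
Let $V=\lim\vp_t/t$. It is the orthogonal projection of $v$ onto the invariant
functions, and $|V|\le1$. We expand functions on $\M$ as
$u=\sum u_k(p)e^{ik\het}$. The velocity has only the modes $k=\pm1$. Since
$\|V\|_2^2=\langle V,v\rangle$, it suffices to show that $V_{\pm1}=0$.

Let $Y=i(e^{i\het}\partial_Z-e^{-i\het}\partial_{\bar Z})$. It generates a measure
preserving flow $T_\perp^s$. Suppose that $u$ vanishes near the vertices and that
$u,Xu,Yu\in L^2$. Integration by parts gives
$\|\partial_Zu_k\|_2=\|\partial_{\bar Z}u_k\|_2$; denote this number by $e_k$. We have
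$(Xu)_k=\partial_Zu_{k-1}+\partial_{\bar Z}u_{k+1}$ and
$-i(Yu)_k=\partial_Zu_{k-1}-\partial_{\bar Z}u_{k+1}$. Hence
$\re\langle(Xu)_k,-i(Yu)_k\rangle=e_{k-1}^2-e_{k+1}^2$. Summing over $k=2,4,\dots$, or
over $k=-2,-4,\dots$, we obtain
\begin{equation}   \label{energy_eq}
e_{\pm1}^2\le\|Xu\|_2\|Yu\|_2.
\end{equation}

Let $R>1$ and $0<\de<1/2$. Let $d(p,\het)$ be the distance from $p$ to the
vertices in the flat metric for which $RX$ and $Y/R$ are orthonormal. A point
with $d\le s$ is joined to a vertex by a segment whose vector lies in an ellipse
of area $\pi s^2$. The total cone angle of $S/\si$ is finite, so polar coordinates
give $\mu\{d\le s\}\le Cs^2$, uniformly in $R$. Let $\chi=0$ for $d\le\de^2$, let
$\chi=1$ for $d\ge\de$, and let $\chi=\log(d/\de^2)/\log(1/\de)$ in between. Then
$$
R^2\|X\chi\|_2^2+R^{-2}\|Y\chi\|_2^2\le\frac1{\log^2(1/\de)}
\int_{\de^2<d<\de}\frac{d\mu}{d^2}\le\frac{C}{\log(1/\de)}.
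$$
Set $h=\de^2/(2R)$ and $W=h^{-1}\int_0^hV\circ T_\perp^s\,ds$. Where $d>\de^2/2$, this is an
average of translates of $V$ in a flat chart, so $XW=0$ there. Also
$R^{-1}YW=2\de^{-2}(V\circ T^h_\perp-V)$. Hence $R^{-1}YW\to0$ and $W\to V$ in $L^2$ as
$R\to\infty$. For $u=\chi W$ it follows that
$$
\|Xu\|_2\|Yu\|_2\le\frac{C}{\log(1/\de)}+o(1),\qquad\|u-V\|_2\le C\de+o(1).
$$
Let $R\to\infty$ and then $\de\to0$. By equation~\eqref{energy_eq}, $V_{\pm1}$ have zero
gradient, so they are constant on $S$. But $V_{\pm1}\circ\si=e^{\mp2i\ga}V_{\pm1}$. Thus they
vanish.
\end{proof}
\end{prop}

\subsection{Main result}   \label{main_sub}
\hfill \break Let $\{\cdot\}$ denote the fractional part. For integers $j\ge0$ set
\begin{equation}   \label{lambda_eq}
\la_j=\frac{\pi}{\al}\left\{-\frac{(2j+1)\ga}{\pi}\right\},\qquad\text{so that}\quad
e^{2i\al\la_j}=e^{-2i(2j+1)\ga}.
\end{equation}
Let $J$ be the set of $j$ such that $\la_j\le1/20$. Since $\ga/\pi$ is irrational, all
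$\la_j$ are positive and $\inf_{j\in J}\la_j=0$.

\begin{thm}   \label{main_thm}
Let $\ga/\pi$ be irrational and let $b_0,b_1>0$. There is a set $\E$ of admissible
parameters with the following properties.

\noindent 1. The set $\E$ is meagre and has Lebesgue measure zero. For all but
countably many $\rho$, its intersection with the ray $\arg\ell=\rho$ is countable.

\noindent 2. Let $\ell\notin\E$ be admissible. Then for every $q>0$
$$
\lim_{t\to\infty}\frac{\log\int|x_t|^q\,d\mu}{\log t}=
\lim_{t\to\infty}\frac{\log\int|\vp_t|^q\,d\mu}{\log t}=q,
$$
whereas $\int|\vp_t|^q\,d\mu=o(t^q)$.
\begin{proof}
In section~\ref{faber_sub} we define a number $c_j(\ell)$ for each $j\in J$. Let $\E$ be
the set of admissible $\ell$ such that $c_j(\ell)=0$ for some $j\in J$. Claim 1 follows
from Theorem~\ref{nonzero_thm}.

Let $\ell\notin\E$. By Theorem~\ref{criterion_thm}, for each $j\in J$ we have
$\|x_t\|_1\ge t^{1-5\la_j}$ for all large $t$. Hence $\|x_t\|_1\ge t^{1-o(1)}$. For $q\ge1$ we
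have $\int|x_t|^qd\mu\ge\|x_t\|_1^q$. For $q<1$ we have
$\int|x_t|^qd\mu\ge t^{q-1}\|x_t\|_1$. Together with $|x_t|\le|\vp_t|\le t$, this gives both
limits. The last assertion follows from Proposition~\ref{drift_prop} by dominated
convergence.
\end{proof}
\end{thm}

\subsection{Examples and applications}   \label{appl_sub}

\begin{corol}   \label{tail_cor}
Let $\ell\notin\E$ be admissible, and let $0<\ve<1$.

\noindent 1. For all large $t$ we have $\mu\{|x_t|\ge t^{1-\ve}\}\ge t^{-\ve}$.

\noindent 2. The autocorrelation $a(t)=\int v_h\cdot v_h\circ T^t\,d\mu$ is not $O(t^{-\ve})$.
\begin{proof}
For large $t$ we have
$t^{1-\ve/2}\le\|x_t\|_1\le t^{1-\ve}+t\,\mu\{|x_t|\ge t^{1-\ve}\}$, which gives claim 1. Claim 2
follows from $\|x_t\|_2^2=2\int_0^t(t-s)a(s)\,ds$.
\end{proof}
\end{corol}

\begin{corol}   \label{cylinder_cor}
For every admissible $\ell$, the billiard on the $\Z$-periodic polygonal surface
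$\tP/i\ell\Z$ is conservative. If $\ell\notin\E$, the mean square displacement along this
surface is $t^{2-o(1)}$.
\begin{proof}
By Proposition~\ref{drift_prop}, the Birkhoff averages of the bounded function $x_1$
under $T^1$ tend to zero. By \cite[Proposition 1]{CG}, the cocycle $(x_n)$ is then
recurrent. The $\Z$-valued cocycle that defines the cover differs from $x_n/|\ell|$ by a
bounded amount, so the skew product is conservative \cite[section 1.1]{CG}. The second
claim is contained in Theorem~\ref{main_thm}.
\end{proof}
\end{corol}

\begin{exa}   \label{horizon_exa}
{\em Take the lattice $\Z^2$ and a square obstacle whose diagonal has length $6/5$ and makes
the angle $\pi/8$ with an axis. Its translates are disjoint, because
$6/5<\cos\frac\pi8+\sin\frac\pi8<\sqrt2$. Every nonzero integer linear form maps it onto an
interval of length at least $\frac65\cos\frac\pi8>1$. Hence every line meets the interior of an
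obstacle, and by compactness the free paths are bounded. Both properties persist for nearby
parallelograms. Thus Theorem~\ref{main_thm} applies to almost every table in an open set of
tables with finite horizon.}
\end{exa}

\begin{rem}   \label{rect_rem}
{\em For $\ga=\pi/2$, formula~\eqref{lambda_eq} gives $\la_j=1/3$ for all $j$, and $1-\la_j=2/3$ is
the diffusion rate found in \cite{DHL}. We have not tried to optimize the factor $5$ in the
bound $t^{1-5\la_j}$, since for irrational angles it does not affect the result. We do not know
whether Theorem~\ref{main_thm} holds with $\E=\emptyset$.}
\end{rem}

\section{Almost invariant functions: A criterion for fast transport}
\label{criterion}

In sections~\ref{kernel_sub} and~\ref{faber_sub} the parameter $\ell$ is admissible or
infinite, except in Definition~\ref{c_def}.

\subsection{A Cauchy kernel on the unfolding}   \label{kernel_sub}
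\hfill \break Let $\nu$ be a Beltrami differential on $Q$ with $\|\nu\|_\infty<1$. We transport it
to $\C$ by $w$ and set $w_\nu=f^\nu\circ w$. A holomorphic function of $w_\nu$ will be called
{\em $\nu$-holomorphic}. The basic example is
$$
\nu_z=z\,d\bar Z/dZ,\qquad|z|<1.
$$
A $\nu_z$-holomorphic function is locally, on $S$, a holomorphic function of $Z_z=Z+z\bar Z$.

\begin{defin}   \label{adapted_def}
{\em A pair $(z,\nu)$ is {\em adapted} if $\|\nu\|_\infty<1$ and $\nu=\nu_z$ on $N$.}
\end{defin}

Let $(z,\nu)$ be adapted. On $N$ set $\zeta_z=\log Z_z=\zeta_0+\log(1+z\bar Z/Z)$, with the principal
branch in the last term. The map $Z\mapsto Z_z$ is a real linear isomorphism, and
$|Z_z|\ge(1-|z|)|Z|$. Hence $\zeta_z$ is injective, and its image contains the half-plane
$\re\zeta<\log((1-|z|)r_0)$. The function
$$
G=w_\nu\circ\zeta_z^{-1}
$$
is univalent on this image. For $p\in Q$ it omits the value $w_\nu(p)$ on the half-plane
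$$
H(p)=\{\zeta:\ \re\zeta<\log((1-|z|)r(p))\}.
$$
For $\zeta\in H(p)$ we set
\begin{equation}   \label{kernel_eq}
K(\zeta,p)=\frac{G'(\zeta)}{G(\zeta)-w_\nu(p)}.
\end{equation}
This is unchanged if $w_\nu$ is composed with a complex affine map. Thus $K$ depends only on the
conformal structure $\nu$ and on the chart $\zeta_z$. We write $K_z$ when $\nu=\nu_z$. A point, or a
vertical line, is {\em deep} for $p$ if it lies in $H(p)$ at distance at least $2$ from the
boundary.

\begin{lem}   \label{kernel_lem}
{\em 1.} The kernel $K$ is holomorphic in $\zeta$. It is $\nu$-holomorphic and injective in $p$. If
the adapted pair $(z,\nu)$ depends holomorphically on parameters, so does $K$. We have
\begin{equation}   \label{koebe_eq}
|K(\zeta,p)|\le4/\dist(\zeta,\partial H(p)).
\end{equation}

\noindent{\em 2.} Set $z'=e^{4i\ga}z$. Then $K_{z'}(\zeta+2i\al,\si p)=K_z(\zeta,p)$.

\noindent{\em 3.} If the line $\re\zeta=-D$ is deep for $p$, then for $R\ge2$ and $y_0\in\R$
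$$
\int_{|y-y_0|\le2R}|K(-D+iy,p)|^2\,dy\le C\log R,
$$
with an absolute constant $C$.

\noindent{\em 4.} If $\|\nu\|_\infty\le1/4$ and $\zeta$ is deep for $p$, then
$$
|K(\zeta,p)|\le C(1+|\zeta-w(p)|)^{-3/5},
$$
where $C$ depends only on the table and on $r_0$.
\begin{proof}
1. The first two assertions are clear from equation~\eqref{kernel_eq}, and the inequality is
(A). Let $\Gamma\subset N$ be a smooth loop whose image under $\zeta_z$ winds once around $\zeta$. Then
$$
G(\zeta)=\frac1{2\pi i}\oint_\Gamma\frac{w_\nu\,d\zeta_z}{\zeta_z-\zeta}.
$$
The same loop serves for nearby parameters. By (B), the integrand is holomorphic in them.
Hence so are $G$, $G'$ and $K$.

\noindent 2. Locally $Z_{z'}\circ\si=e^{2i\ga}Z_z+\text{const}$. Thus $\si$ is conformal from $\nu_z$ to
$\nu_{z'}$, and $w_{\nu_{z'}}\circ\si$ is an affine function of $w_{\nu_z}$. Moreover,
$\zeta_{z'}\circ\si=\zeta_z+2i\al$.

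\noindent 3. Let $\Pi$ be the rectangle $|\re\zeta+D|\le1$, $|\im\zeta-y_0|\le2R+1$. On $H(p)$ the kernel
is the derivative of $\log(G-w_\nu(p))$. Join two points of $\Pi$ by going a distance $R$ to the left,
then vertically, and then back to the right. By equation~\eqref{koebe_eq}, the integral of $|K|$
along this path is at most $C\log R$. Therefore $G(\Pi)$ lies in an annulus centered at $w_\nu(p)$
whose radii have ratio at most $R^C$. Since $G$ is injective,
$$
\iint_\Pi|K|^2=\iint_{G(\Pi)}\frac{d\re a\;d\im a}{|a-w_\nu(p)|^2}\le2\pi C\log R.
$$
The claim follows from the sub-mean value inequality for $|K|^2$ on unit discs.

\noindent 4. We have $|z|\le1/4$, so by Lemma~\ref{plane_lem} the function $w-\zeta_z$ is bounded on $N$,
uniformly in $z$. Let $|\zeta'-\zeta|=1$. Then the points $a=w(\zeta_z^{-1}\zeta)$ and
$b=w(\zeta_z^{-1}\zeta')$ are within a distance $C_1$ of $\zeta$. If $|\zeta-w(p)|\ge3C_1$, we apply (C)
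with $c=w(p)$ and obtain
$$
|G(\zeta')-G(\zeta)|\le C|\zeta-w(p)|^{-3/5}|G(\zeta)-w_\nu(p)|.
$$
Cauchy's estimate for $G'(\zeta)$ gives the claim. If $|\zeta-w(p)|<3C_1$, we use $|K|\le2$.
\end{proof}
\end{lem}

\subsection{Faber functions}   \label{faber_sub}
\hfill \break Let $0<\la\le1/20$, and let $(z,\nu)$ be adapted with $\|\nu\|_\infty\le1/4$. We set
\begin{equation}   \label{faber_eq}
F(z,\nu;p)=\int_{\re\zeta=-D}K(\zeta,p)^2e^{-\la\zeta}\,d\zeta,
\end{equation}
where the line is deep for $p$ and is oriented upward. This is an analog of a Faber polynomial,
with a non-integer degree. We square the kernel to make the integral converge.

\begin{lem}   \label{faber_lem}
{\em 1.} The integral converges and does not depend on $D$. It is $\nu$-holomorphic in $p$ on all
of $Q$, it depends holomorphically on parameters, and
\begin{equation}   \label{faber_bound_eq}
|F(z,\nu;p)|\le Cr(p)^{-\la}
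\end{equation}
uniformly in $(z,\nu)$.

\noindent{\em 2.} We have $F(0,0;p)=2\pi i\la\,e^{-\la w(p)}$.
\begin{proof}
1. By claim 4 of Lemma~\ref{kernel_lem}, the integrand is at most
$Ce^{\la D}(1+|\im\zeta-\im w(p)|)^{-6/5}$. This gives locally uniform convergence, and it allows us to
shift the line. Taking $-D=\log((1-|z|)r(p))-2$ gives the bound.

\noindent 2. Here we may take $w_\nu=w$. By Lemma~\ref{plane_lem}, on the line $\re\zeta=-D$ we have
$K^2=(\zeta-w(p))^{-2}(1+O(e^{-\pi D/\al}))$ as $D\to\infty$. Since $\la<\pi/\al$, the contribution of the error
tends to zero. For the main term, close the contour to the right and take the residue at $w(p)$.
\end{proof}
\end{lem}

In particular, $F$ does not depend on the choice of $r_0$. For $|z|<1/4$ we expand
$$
F(z,\nu_z;p)=\sum_{k\ge0}\Phi_k(p)z^k.
$$
Cauchy's formula on the circle $|z|=1/8$ gives $|\Phi_k|\le C8^kr^{-\la}$.

\begin{defin}   \label{c_def}
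{\em Let $\ell$ be admissible, let $j\in J$, and take $\la=\la_j$. We set}
\begin{equation}   \label{c_eq}
c_j(\ell)=\sum_{n=0,1}\int_{P^n}\left(e^{-i\rho_n}\Phi_j-e^{i\rho_n}\Phi_{j+1}\right)dA.
\end{equation}
\end{defin}

\subsection{The lower bound}   \label{lower_sub}
\hfill \break Fix an admissible $\ell$ and $j\in J$, and write $\la=\la_j$. The constants below may depend on
these data, but not on $R$.

\begin{prop}   \label{test_prop}
For $R\ge2$ there is a function $f_R$ on $\M$, smooth along orbits, such that
$$
\|f_R\|_\infty\le CR^{3\la}\log R,\qquad\|Xf_R\|_1\le CR^{3\la-1}\log R,
$$
and
$$
\lim_{R\to\infty}\int f_R\,v_h\,d\mu=\frac{(-1)^jc_j(\ell)}{4\operatorname{area}(P)}.
$$
\begin{proof}
Let $\chi:Q\to[0,1]$ be a smooth function of $r$ that vanishes for $r\le r_0/(2R)$, equals $1$ for
$r\ge r_0/R$, and satisfies $|\nabla\chi|\le CR$. Then $\|X\chi\|_1\le C/R$. Let $\eta:\R\to[0,1]$ be a smooth
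function equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Set
$$
h=\im w,\qquad\kappa=1-R^{-2},\qquad D=\log(2R^3/r_0)+2.
$$
The line $\re\zeta=-D$ is deep for all $p\in\supp\chi$ and all $|z|\le\kappa$. Also $e^{\la D}\le CR^{3\la}$. We define
$$
\Psi_R(z,p)=\chi(p)\int_{\re\zeta=-D}K_z(\zeta,p)^2e^{-\la\zeta}\,
\eta\left(\frac{\im\zeta-h(p)}{R}\right)d\zeta,
$$
$$
f_R(p,\het)=e^{-i(2j+1)\het}\,\Psi_R(-\kappa e^{2i\het},p).
$$
We have $h\circ\si=h+2\al$. By claim 2 of Lemma~\ref{kernel_lem}, the substitution
$(p,\het)\mapsto(\si p,\het+2\ga)$ multiplies $f_R$ by $e^{-2i(2j+1)\ga}e^{-2i\al\la}$. This factor is $1$, by
equation~\eqref{lambda_eq}. Thus $f_R$ is a function on $\M$. It is smooth in $p$. The bound on
$\|f_R\|_\infty$ is claim 3 of Lemma~\ref{kernel_lem}.

\medskip

Next we estimate $Xf_R$. Let $z=-\kappa e^{2i\het}$. Then $XZ_z=(1-\kappa)e^{i\het}$, and the map $Z\mapsto Z_z$ has
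Jacobian $1-\kappa^2$. Fix $\zeta=-D+iy$. On $\supp\chi\subset Q$, the function $K_z(\zeta,\cdot)$ is holomorphic in
$Z_z$ and injective, and its modulus is at most $2$. Hence its image has area at most $4\pi$. Set
$$
k(y,p,\het)=|XK_z(-D+iy,p)|^2\,1_{\supp\chi}(p).
$$
Since $S$ is a double cover of $Q$, we obtain
$$
\int_Sk(y,p,\het)\,dA(p)\le8\pi\,\frac{(1-\kappa)^2}{1-\kappa^2}\le\frac{8\pi}{R^2}.
$$
The function $k$ is invariant under $(y,p,\het)\mapsto(y+2\al,\si p,\het+2\ga)$. Comparing two fundamental
domains for this map gives
\begin{equation}   \label{transport_eq}
\int_\M\int_\R k\,dy\,d\mu=\frac{1}{4\pi\operatorname{area}(P)}\int_0^{2\pi}\!\!\int_0^{2\al}\!\!\int_Sk\,dA\,dy\,d\het
\le\frac{C}{R^2}.
\end{equation}
There are three terms in $Xf_R$. In each of them $y$ ranges over $|y-h(p)|\le2R$, so claim 3 of
Lemma~\ref{kernel_lem} applies. The term containing $X\chi$ has $L^1$ norm at most
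$Ce^{\la D}\|X\chi\|_1\log R$. The term containing $\eta'$ has $L^1$ norm at most
$Ce^{\la D}R^{-1}\|Xh\|_1\log R$, and $\|Xh\|_1<\infty$ by Lemma~\ref{plane_lem}. By the Cauchy-Schwarz
inequality and equation~\eqref{transport_eq}, the term containing $2K_z\,XK_z$ has $L^1$ norm at most
$Ce^{\la D}R^{-1}(\log R)^{1/2}$. This proves the bound on $\|Xf_R\|_1$.

\medskip

Finally, $\Psi_R(z,p)$ is holomorphic in $z$ near the closed disc $|z|\le\kappa$, because the cutoffs do not
depend on $z$. Let $\Psi_{R,k}(p)$ be its Taylor coefficients. By equation~\eqref{rho_eq}, for $p\in P^n$ and
$n=0,1$,
$$
\frac1{2\pi}\int_0^{2\pi}f_R\,v_h\,d\het=\frac{(-\kappa)^j}{2}
\left(e^{-i\rho_n}\Psi_{R,j}-\kappa e^{i\rho_n}\Psi_{R,j+1}\right).
$$
We compute these coefficients on the circle $|z|=1/8$, where claim 4 of Lemma~\ref{kernel_lem} is
available. On this circle
$$
|\Psi_R(z,p)-\chi(p)F(z,\nu_z;p)|\le Ce^{\la D}\int_{|y|\ge R}|y|^{-6/5}dy\le CR^{3\la-1/5}.
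$$
The right side tends to zero, since $\la\le1/20$. Hence $\Psi_{R,k}-\chi\Phi_k\to0$ uniformly for $k=j,j+1$. As
$R\to\infty$, we have $\kappa\to1$ and $\chi\to1$, and $r^{-\la}$ is integrable on $P^0\cup P^1$. The formula for the
limit follows.
\end{proof}
\end{prop}

\begin{thm}   \label{criterion_thm}
Let $\ell$ be admissible and let $j\in J$. If $c_j(\ell)\ne0$, then
$$
\|x_t\|_1\ge t^{1-5\la_j}
$$
for all sufficiently large $t$.
\begin{proof}
We have $\|f_R\circ T^{-s}-f_R\|_1\le s\|Xf_R\|_1$ for $s>0$, and $|v_h|\le1$. Therefore
$$
\|f_R\|_\infty\|x_t\|_1\ge\left|\int_0^t\!\int f_R\circ T^{-s}\cdot v_h\,d\mu\,ds\right|
\ge t\left(\left|\int f_R\,v_h\,d\mu\right|-t\|Xf_R\|_1\right).
$$
Define $R$ by $t=R^{1-4\la}$. By Proposition~\ref{test_prop}, $t\|Xf_R\|_1\le CR^{-\la}\log R\to0$, and the
expression in parentheses has a positive limit. Thus for large $t$
$$
\|x_t\|_1\ge\frac{t}{CR^{3\la}\log R}\ge tR^{-4\la}=t^{1-4\la/(1-4\la)}\ge t^{1-5\la}.
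$$
\end{proof}
\end{thm}

\section{Nonvanishing of the correlations}   \label{nonvanishing}

We fix $j\in J$ and $\la=\la_j$. A superscript $\ell$ or $\infty$ on $F$ indicates the surface on which it is
defined.

\subsection{Analytic dependence on the table}   \label{analytic_sub}

\begin{lem}   \label{analytic_lem}
The function $c_j$ is real analytic on the set of admissible parameters.
\begin{proof}
Let $\ell_0$ be admissible, with lattice $\Lambda_0$. Choose a smooth even function $\be$ that equals $1$ near
$O$ and whose $\Lambda_0$-translates have disjoint compact supports. Set
$$
b(\xi)=\xi-\sum_{\om\in\Lambda_0}(\xi-\om)\be(\xi-\om).
$$
Then $b$ is odd, it vanishes near $O$, and $b(\xi+\om)=b(\xi)+\om$. We take $r_0$ so small that $b$ vanishes
within the distance $2r_0$ of $O$. For small $u=u_1+iu_2$ set $\ell=(1+u)\ell_0$. The map
$\psi_u(\xi)=\xi+ub(\xi)$ induces a diffeomorphism from the table with parameter $\ell_0$ to the table with
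parameter $\ell$. It is odd, and it is the identity near the obstacle. Applying it in every copy, we obtain a
quasiconformal map $\psi_u:Q_{\ell_0}\to Q_\ell$, which is the identity on $N$.

On $P^n$ set $B_1=g_n(b)$ and $B_2=g_n(ib)$. Locally, up to an additive constant,
$$
Z_z\circ\psi_u=Z+z\bar Z+u_1(B_1+z\bar B_1)+u_2(B_2+z\bar B_2).
$$
The derivatives of $B_1,B_2$ are bounded uniformly in $n$. Hence the Beltrami coefficient $\nu(z,u_1,u_2)$ of
this function extends holomorphically to $|z|<1/6$ and to small {\em complex} $u_1,u_2$. It has norm at most
$1/4$, and it equals $\nu_z$ on $N$. The Faber function depends only on the conformal structure and on the chart
$\zeta_z$. Thus, for real $u_1,u_2$,
$$
F^\ell(z,\nu_z;\psi_up)=F^{\ell_0}(z,\nu(z,u_1,u_2);p).
$$
By Lemma~\ref{faber_lem}, the right side is holomorphic in $(z,u_1,u_2)$ and bounded by $Cr(p)^{-\la}$. The Jacobian
of $\psi_u$ is a polynomial in $u_1,u_2$ with bounded coefficients, and $e^{\pm i\rho}$ are real analytic in $\ell$. The
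claim follows by changing variables in equation~\eqref{c_eq}.
\end{proof}
\end{lem}

\subsection{Small obstacles}   \label{small_sub}
\hfill \break We will let $|\ell|\to\infty$ with $\rho$ fixed. The lattice enters the answer through the function
\begin{equation}   \label{E_eq}
E(z)=\lim_{L\to\infty}\sum_{\om\in\Z[i],\ 0<|\om|\le L}\frac1{(\om+z\bar\om)^2}.
\end{equation}
The proof of the next lemma shows that the limit exists uniformly for $|z|\le1/8$.

\begin{lem}   \label{expansion_lem}
Let $n\in\{0,1\}$. There are functions $A_n,B_n$ holomorphic in $|z|<1/4$, and a bounded measurable function $C_n$ on
the circle $|z|=1/8$, none of them depending on $\ell$, such that on this circle
$$
\int_{P^n}F^\ell(z,\nu_z;p)\,dA=|\ell|^2A_n(z)+C_n(z)-B_n(z)e^{-2i\rho_n}E(ze^{-2i\rho_n})+o(1).
$$
The error is uniformly bounded and tends to zero for each $z$. Moreover, $B_n(0)\ne0$.
\begin{proof}
We use the same $r_0$ for all large $\ell$ and for $\ell=\infty$. Fix $r_1$ such that the disc $\Delta=\{|\xi|<r_1\}$ contains
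the $2r_0$-neighborhood of $O$. Let $|z|\le1/8$, and write $a_z=a+z\bar a$ for $a\in\C$. Let $\Omega$ be the fundamental
square of $\Lambda$ centered at $0$. In the copy with index $m\in\Z$ we take $Z=g_m(\xi)$, where $\xi\in\Omega$ if $\ell$ is
finite. On the corresponding copy in $Q_\infty$, including its point at infinity, $s=Z_z^{-2}$ is a $\nu_z$-holomorphic
coordinate.

\medskip

\noindent a) {\em Comparison with the single obstacle.} Let $\wp$ be the Weierstrass function of the lattice
$\{(g_m\om)_z:\om\in\Lambda\}$, evaluated at $Z_z$. It maps the quotient of the torus by $\iota$ onto the Riemann sphere,
conformally for $\nu_z$. After division by $|\ell|$, these lattices form a relatively compact family. Hence, uniformly in
$m$ and $z$,
\begin{equation}   \label{wp_eq}
\wp-Z_z^{-2}=O(|\xi|^2|\ell|^{-4})\quad\text{on }\Omega,
\end{equation}
and the gradient of this difference is $O(|\ell|^{-4})$ on $2\Delta$. Let $\be$ be a smooth radial function equal to $0$ on
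$\Delta$ and to $1$ outside $2\Delta$. Define $\psi:Q_\ell\to Q_\infty$, copy by copy, by
$$
s\circ\psi=Z_z^{-2}+\be\cdot(\wp-Z_z^{-2}).
$$
For large $\ell$, the right side is a local homeomorphism from the quotient of the whole torus by $\iota$ to the sphere.
Both spaces are spheres, so it is a homeomorphism. The map $\psi$ is the identity on $\Delta$, so it respects the obstacle
and the gluings. It is conformal for $\nu_z$ outside the annuli $2\Delta\setminus\Delta$, and its complex dilatation on them is
$O(|\ell|^{-4})$.

Let $\nu'$ be the image of the structure $\nu_z$ under $\psi$. Then $\nu'=\nu_z$ on $N$, we have
$\|\nu'-\nu_z\|_\infty\le C|\ell|^{-4}$, and
$$
F^\ell(z,\nu_z;p)=F^\infty(z,\nu';\psi p).
$$
By Lemma~\ref{faber_lem}, the function $u\mapsto F^\infty(z,\nu_z+u(\nu'-\nu_z);\psi p)$ is holomorphic and bounded by
$Cr(p)^{-\la}$ for $|u|<|\ell|^4/C$. The Schwarz lemma gives
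$$
|F^\ell(z,\nu_z;p)-F^\infty(z,\nu_z;\psi p)|\le C|\ell|^{-4}r(p)^{-\la}.
$$
The area of $P^n$ is less than $|\ell|^2$. Thus, with an error $O(|\ell|^{-2})$, we may integrate $F^\infty(z,\nu_z;\psi p)$
instead of $F^\ell(z,\nu_z;p)$.

\medskip

\noindent b) {\em Expansion at infinity.} On the copy $n$ of $Q_\infty$, outside $\Delta$, we have
$$
F^\infty(z,\nu_z;\cdot)=A_n(z)+B_n(z)s+O(|s|^2).
$$
The coefficients are given by Cauchy integrals over a fixed loop, so they are holomorphic in $z$. For $z=0$, both $w$ and
$s$ are local coordinates at the point at infinity. By claim 2 of Lemma~\ref{faber_lem}, $B_n(0)\ne0$.

The integral over $\Delta\setminus O$ does not depend on $\ell$. Over $\Omega\setminus\Delta$, the constant term contributes
$A_n(z)(|\ell|^2-\pi r_1^2)$. By equation~\eqref{wp_eq}, $s\circ\psi=O(|\xi|^{-2})$, and $s\circ\psi\to Z_z^{-2}$ pointwise. By dominated
convergence, the contribution of the remainder $O(|s|^2)$ is bounded and has a limit that does not depend on $\rho$. We
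collect the terms that are independent of $\ell$ into $C_n(z)$. It remains to integrate $s\circ\psi$.

\medskip

\noindent c) {\em The linear term.} By equation~\eqref{wp_eq},
$$
\int_{\Omega\setminus\Delta}s\circ\psi\,dA=I+O(|\ell|^{-4}),\qquad
I=\int_{\Omega\setminus\Delta}Z_z^{-2}dA+\int_\Omega(\wp-Z_z^{-2})\,dA.
$$
Let $\Omega_L$ be the union of the squares $\Omega+\om$ with $\om\in\Lambda$, $|\om|\le L$. The Weierstrass series for $\wp-Z_z^{-2}$
converges uniformly for $\xi\in\Omega$ and $|z|\le1/8$. Integrating it term by term, we obtain
$$
I=\lim_{L\to\infty}\Bigg(\int_{\Omega_L\setminus\Delta}Z_z^{-2}dA-|\ell|^2\sum_{\om\in\Lambda,\ 0<|\om|\le L}(g_n\om)_z^{-2}\Bigg).
$$
The function $Z_z^{-2}=Z^{-2}(1+z\bar Z/Z)^{-2}$ has mean zero on every circle about the origin. The set $\Omega_L$ differs
from the disc of radius $L$ by a set of area $O(L)$, on which $Z_z^{-2}=O(L^{-2})$. Hence the integral tends to zero,
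uniformly in $z$, and the sum converges uniformly. By equation~\eqref{rho_eq}, $I=-e^{-2i\rho_n}E(ze^{-2i\rho_n})$.
\end{proof}
\end{lem}

\begin{lem}   \label{hecke_lem}
Write $E(z)=\sum_{k\ge0}(-1)^k(k+1)H_kz^k$. Then $H_k=0$ for even $k$, and $H_k\ne0$ for odd $k$.
\begin{proof}
By the uniform convergence in equation~\eqref{E_eq},
$$
H_k=\lim_{L\to\infty}\sum_{\om\in\Z[i],\ 0<|\om|\le L}\left(\frac{\bar\om}{|\om|}\right)^{2k+2}\frac1{|\om|^2}.
$$
The substitution $\om\mapsto i\om$ multiplies the sum by $(-1)^{k+1}$, which settles the even case. For odd $k$, the formula
$\chi_k((\om))=(\bar\om/|\om|)^{2k+2}$ defines a Hecke character of infinite order on the ideals of $\Z[i]$. The Dirichlet
series of $L(\cdot,\chi_k)$ converges at $1$, with sum $H_k/4$. By Abel's theorem, $H_k=4L(1,\chi_k)$. A theorem of Hecke
\cite{He} says that the $L$-function of such a character is entire and does not vanish at $1$. See also
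\cite[chapters XIV and XV]{La}.
\end{proof}
\end{lem}

We can now verify the criterion of section~\ref{criterion}.

\begin{thm}   \label{nonzero_thm}
Let $j\in J$. For all but finitely many $\rho$ modulo $2\pi$, the zeros of $c_j$ on the admissible part of the ray
$\arg\ell=\rho$ are isolated. The zero set of $c_j$ is nowhere dense and has Lebesgue measure zero.
\begin{proof}
We take the coefficients of $z^j$ and $z^{j+1}$ in Lemma~\ref{expansion_lem}, by Cauchy's formula on $|z|=1/8$, and
substitute them into equation~\eqref{c_eq}. This gives
$$
c_j(\ell)=|\ell|^2p_1(\rho)+p_2(\rho)+o(1)\qquad\text{as }|\ell|\to\infty,
$$
where $p_1,p_2$ are trigonometric polynomials. Let us find the coefficient of $e^{-i(2j+3)\rho}$ in $p_2$.

The functions $C_n$ contribute only the harmonics $e^{\pm i\rho}$. The remaining part of the term with index $n$ is a
combination of $e^{-ik\rho_n}$ with $1\le k\le2j+3$. Since $\rho_1=2\ga-\rho$, the term $n=1$ does not contribute. In the
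term $n=0$, the harmonic $k=2j+3$ arises only from $B_0(0)$, multiplied by the coefficient of $z^j$ or of $z^{j+1}$ in $E$.
Thus the coefficient in question is
$$
(-1)^{j+1}B_0(0)\big((j+1)H_j+(j+2)H_{j+1}\big).
$$
By Lemma~\ref{hecke_lem}, exactly one of $H_j,H_{j+1}$ is nonzero. By Lemma~\ref{expansion_lem}, $B_0(0)\ne0$. Hence $p_2$ is a
nonzero trigonometric polynomial, and it has finitely many zeros.

If $c_j$ vanishes identically on the admissible part of the ray $\arg\ell=\rho$, then $p_1(\rho)=p_2(\rho)=0$. Thus this happens
for at most finitely many $\rho$. Both claims now follow from Lemma~\ref{analytic_lem}, since the admissible set and its
intersections with the rays are connected.
\end{proof}
\end{thm}

\end{document}
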